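\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Continuous spectrum of Pauli and Dirac operators]{Continuous spectrum of Pauli and Dirac operators: the critical decay of the magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

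\begin{document}

\begin{abstract}
We determine how fast a magnetic field in $\R^3$ must decay to force absolute continuity of the Pauli operator. If $B(x)=O(|x|^{-1}(\log|x|)^{-a})$ with $a>1/4$, then the spectrum in $(0,\infty)$ is purely absolutely continuous. For every $a<1/4$ we construct a smooth field with this decay for which the spectrum in $(0,\infty)$ is purely singular continuous. The same results hold for magnetic Dirac operators.
\end{abstract}

\maketitle

\section{\bf Introduction and outline of the paper}

This paper is about the continuous spectrum of the Pauli operator
\[
H_A=\big(\sigma\cdot(P-A)\big)^2=(P-A)^2-\sigma\cdot B\qquad\text{in }L^2(\R^3,\C^2),
\]
where $P=-i\nabla$, $B=\curl A$, and $\sigma$ is the vector of Pauli matrices. We ask which decay of $B$ makes this spectrum absolutely continuous.

Hundertmark and Kova\v r\'\i k \cite{hk} proved that $H_A$ has no positive eigenvalues if $B(x)=o(|x|^{-1})$. They name the limiting absorption principle, scattering theory and dispersive estimates as reasons for wanting such a result. All three also require absolute continuity.

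Proofs of absolute continuity have used stronger hypotheses. Ikebe and Sait\=o \cite{is} treat magnetic Schr\"odinger operators with $B(x)=O(|x|^{-1-\delta})$. The commutator method of \cite{abg} leads to conditions of the type $\int^\infty\varepsilon(r)\,dr/r<\infty$, where $\varepsilon(|x|)$ bounds $|x||B(x)|$. If one only knows that $\varepsilon\to0$, the Mourre estimate survives, but that theory does not identify the continuous spectrum; see the discussion in \cite{gm}. As for examples, the planar fields of Miller and Simon \cite{ms} produce dense point spectrum, but only when $|x||B(x)|$ does not tend to zero.

We show that the hypothesis of \cite{hk} allows the absolutely continuous spectrum to disappear altogether, and we locate the transition. Consider the condition
\begin{equation}\label{decay}
|B(x)|\le\frac{C}{(1+|x|)\log^a(2+|x|)} .
\end{equation}
\begin{itemize}
\item If $a>1/4$, the spectrum of $H_A$ in $(0,\infty)$ is \emph{purely absolutely continuous} (Theorem \ref{thm-ac}). No bounds on derivatives of $B$ are needed.
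\item If $0\le a<1/4$, then for every $C>0$ there is a smooth field satisfying \eqref{decay} for which this spectrum is \emph{purely singular continuous} (Theorem \ref{thm-sc}).
\end{itemize}
For the latter fields the limiting absorption principle fails on every interval of positive energies, and no wave operator, modified or not, intertwines $-\Delta$ with $H_A$. We do not settle the case $a=1/4$.

\begin{remark}
For Schr\"odinger operators on the half-line, potentials of order $1/x$ produce no singular continuous spectrum \cite{ki}, and square integrable potentials preserve the absolutely continuous spectrum; see the survey \cite{dk}. Simon's conjectured extension of the second fact to higher dimensions was recently disproved by Becker and Yang \cite{by}, using lenses arranged in annular blocks. Theirs is the closest construction known to us, and ours also begins with a shell of lenses. Here, however, there is no scalar potential, and the field is so weak that the Mourre estimate holds at every positive energy. Confinement must be accumulated from many weak reflections.
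\end{remark}

The exponent can be understood as follows. At distance $R$, a field of size $\varepsilon/R$ turns a ray by an angle $\varepsilon$. It thus creates path differences $\varepsilon^2R$, which separate energies at distance $1/(\varepsilon^2R)$. A resonant grating of the same strength reflects with probability $\varepsilon^2$ in an energy window of width $1/R$. With one grating for each separated band, the mean reflection probability is $\varepsilon^4$ per dyadic shell. These probabilities are summable exactly when $a>1/4$.

To prove the upper bound we use a first order form of the virial identity of \cite{hk}. It shows that the outgoing profile of the resolvent varies slowly with the energy, and Plancherel's theorem then gains a second factor $\varepsilon$. The concluding square function argument is in the spirit of Carleson \cite{ca}. For the example we build the spectrometer from magnetic waveguides. Channels carried by decaying potentials go back to Yafaev \cite{ya}. Cascades of Mach--Zehnder interferometers are standard in optics, and we tune them by the phase estimation scheme of \cite{gn,cemm}. The accumulation of weak reflections is Pearson's mechanism \cite{pe}; see also \cite{kls}.

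Section \ref{sec-pre} fixes the setting. Sections \ref{sec-comm} and \ref{sec-ac} prove absolute continuity. Sections \ref{sec-guides} and \ref{sec-mirror} describe the parts of the example, which are assembled in Section \ref{sec-sc}. The Dirac operator is treated in Section \ref{sec-dirac}.

\section{\bf Prerequisites and hypotheses}\label{sec-pre}

\subsection{The Poincar\'e gauge}
All magnetic fields below are bounded, continuous and divergence free, and $\wti B(x):=B(x)\wedge x$ tends to zero at infinity. The potential $A(x)=\int_0^1\wti B(tx)\,dt$ is then bounded, tends to zero, and satisfies
\begin{equation}\label{gauge}
\curl A=B,\qquad x\cdot A=0,\qquad A+x\cdot\nabla A=\wti B .
\end{equation}
Hence $T=\sigma\cdot(P-A)$ is self-adjoint on $H^1(\R^3,\C^2)$ with spectrum $\R$, and $H_A=T^2$ has spectrum $[0,\infty)$. Other gauges give unitarily equivalent operators. We use the following case of \cite[Thm.~6.5]{hk}.

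\begin{theorem}\label{thm-hk}
For such fields $H_A$ has no positive eigenvalues.
\end{theorem}

\subsection{Notation}
Scalar products are antilinear in the first argument, $\|\cdot\|$ is the $L^2$ norm, and $r=|x|$. The letter $I$ denotes a compact interval in $(0,\infty)$, and constants implied by $\lesssim$ and $\sim$ may depend on it. We put $\sigma_r=\sigma\cdot x/r$ and $\psi_\pm=\frac12(1\pm\sigma_r)\psi$.

\subsection{Behaviour at infinity}
In the next two sections we impose the following condition. It follows from \eqref{decay} when $a>1/4$.

\begin{assumption}\label{ass}
For large $|x|$ we have $|\wti B(x)|\le\varepsilon(|x|)$, where $\varepsilon$ decreases to zero and
\[
\int^\infty\varepsilon(r)^4\,\log^2\frac1{\varepsilon(r)}\ \frac{dr}{r}<\infty .
\]
\end{assumption}

Enlarging $\varepsilon$, we may and do assume that $\varepsilon(r)\ge1/\log r$ for large $r$.

\section{\bf Dilations and the commutator}\label{sec-comm}

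Let $D=\frac12(x\cdot P+P\cdot x)$ and $W=\sigma\cdot\wti B$. Let $\mathscr D$ be the space of spinors $f$ with $(1+r)f\in H^1$, and put $\|f\|_*=\|f\|+\|Df\|$. The resolvent of $T$ preserves $\mathscr D$, because $i[T,r]=\sigma_r$ is bounded. Integration by parts and \eqref{gauge} give
\begin{equation}\label{virial}
i\la T\varphi,D\psi\ra-i\la D\varphi,T\psi\ra=\la\varphi,(T+W)\psi\ra,\qquad \varphi,\psi\in\mathscr D .
\end{equation}
For $f\in\mathscr D$ and $z=k+i\eta$, with $k\in I$ and $\eta>0$ small, we write
\[
\psi=(T-z)^{-1}f,\qquad \varphi=(T-\bar z)^{-1}f,\qquad F(z)=\la f,\psi\ra,\qquad Q=1+\im F .
\]
Then $\im F=\eta\|\psi\|^2=\eta\|\varphi\|^2$ and $F'=\la\varphi,\psi\ra$. In \eqref{virial} the terms $z\la\varphi,D\psi\ra$ cancel, so
\begin{equation}\label{Fprime}
|zF'(z)+\la\varphi,W\psi\ra|\le2\|f\|_*\|\psi\| .
\end{equation}
In the statements of this and the next section, $f\in C_0^\infty$ is fixed and constants may depend on it.

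\begin{lemma}\label{lem-rough}
We have $Q\lesssim\eta^{-1/30}$ and $\int_{r<\eta^{-1/4}}(|\psi|^2+|\varphi|^2)\,dx\lesssim\eta^{-4/5}$.
\end{lemma}

\begin{proof}
The operator $W$ is $T$-compact, and $T$ has no eigenvalues in $I$. By weak compactness, for every $\gamma>0$ there is $C_\gamma$ such that $\|Wg\|\le\gamma\|g\|+C_\gamma\|(T-k)g\|$ for all $k\in I$ and $g\in H^1$. So \eqref{Fprime} gives, for small $\eta$ and uniformly in $f\in\mathscr D$,
\[
|F'|\le\tfrac1{30}\|\psi\|^2+C\|f\|_*^2\le\frac{|F|}{30\eta}+C\|f\|_*^2 .
\]
Integrating in $\eta$ and polarising, we get
\[
|\la g,(T-z)^{-1}f\ra|\lesssim\eta^{-1/30}\|g\|_*\|f\|_* .
\]
This proves the first bound. Now take $g=\chi\psi$ or $g=\chi\varphi$, where $\chi\ge0$ is a smooth cutoff to $r\lesssim\eta^{-1/4}$. Then $\|g\|_*\lesssim\eta^{-1/4}(1+\|\psi\|)\lesssim\eta^{-3/4-1/60}$, and the second bound follows.
\end{proof}

For fixed $\eta$ put $\wti\psi_k=e^{-ikr}\psi$ and $\wti\varphi_k=e^{ikr}\varphi$. Let $n(g)(r)$ be the $L^2$ norm of $g$ on the sphere of radius $r$.

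\begin{lemma}\label{lem-out}
Let $\epsilon=\varepsilon(\eta^{-1/4})$. For $k,l\in I$,
\begin{gather}
\|\psi_-\|^2+\|\varphi_+\|^2\lesssim\epsilon^2Q/\eta,\qquad |F'|\lesssim\epsilon Q/\eta,\label{out}\\
\|\wti\psi_k-\wti\psi_l\|^2+\|\wti\varphi_k-\wti\varphi_l\|^2\lesssim\epsilon^2\eta^{-2}|k-l|\,\big(Q(k+i\eta)+Q(l+i\eta)\big).\label{holder}
\end{gather}
On spheres enclosing $\supp f$,
\begin{equation}\label{flux}
n(\psi)^2\le2Q+2n(\psi_-)^2,\qquad n(\varphi)^2\le2Q+2n(\varphi_+)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We treat $\psi$. For $\varphi$ one changes the signs of $\eta$ and $\sigma_r$.

Since $x\cdot A=0$, we have $2D=r\sigma_rT+Tr\sigma_r$. Use \eqref{virial} with both arguments equal to $\psi$, then this identity, and then $i[T,r]=\sigma_r$. Up to terms $O(\|\psi\|)$ we find
\[
k\|\psi\|^2+\la\psi,W\psi\ra=2\eta\la\psi,D\psi\ra=2\eta k\la\psi,r\sigma_r\psi\ra\le2\eta k\la\psi,r\psi\ra=k\la\psi,\sigma_r\psi\ra .
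\]
The matrix $W$ anticommutes with $\sigma_r$, because $\wti B\perp x$. Hence
\[
2k\|\psi_-\|^2\le2\|\psi_-\|\|W\psi\|+C\|\psi\| .
\]
By Lemma \ref{lem-rough} and the bound $\epsilon\gtrsim1/|\log\eta|$, both $\|W\psi\|^2$ and $\|\psi\|$ are $O(\epsilon^2Q/\eta)$. This proves the first estimate in \eqref{out}. The second follows from $F'=\la\varphi_+,\psi_+\ra+\la\varphi_-,\psi_-\ra$.

Next, $T\wti\psi_k=i\eta\wti\psi_k+2k(\wti\psi_k)_-+e^{-ikr}f$. Thus $d=\wti\psi_k-\wti\psi_l$ satisfies
\[
Td=i\eta d+2kd_-+2(k-l)(\wti\psi_l)_-+(e^{-ikr}-e^{-ilr})f .
\]
Since $\la d,Td\ra$ is real,
\[
\eta\|d\|^2\le|k-l|\big(2\|(\wti\psi_k)_-\|\|(\wti\psi_l)_-\|+C\|d\|\big),
\]
and \eqref{holder} follows from \eqref{out}. Finally, the divergence theorem gives $n(\psi)^2-2n(\psi_-)^2=2\eta\int_{|x|>r}|\psi|^2\le2Q$.
\end{proof}

\section{\bf Absolute continuity}\label{sec-ac}

On average over the energy, the bound \eqref{out} on $F'$ improves by almost a full power of $\epsilon$.

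\begin{proposition}\label{prop-mean}
Let $\epsilon=\varepsilon(\eta^{-1/8})$, let $L$ be an integer with $2^L\sim\epsilon^{-2}$, and let $J\subset I$ be an interval of length $2^L\eta$. Then
\[
\int_J|F'(k+i\eta)|^2\,dk\lesssim\frac{L^2\epsilon^4}{\eta^2}\int_JQ(k+i\eta)^2\,dk .
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem-out} holds with the present $\epsilon$ at all heights between $\eta$ and $2^L\eta\le\eta^{1/2}$. Join two points of $J+i\eta$ by going up to height $2^L\eta$, across, and down. By \eqref{out}, $\log Q$ changes by $O(L\epsilon)=O(1)$ along this path. So $Q$ is comparable to a constant $Q_J$ on $J+i\eta$.

For $r>\eta^{-1/4}$ put $\Gamma_k(r)=\int_{|x|=r}\wti\varphi_k^{\,*}\,W\wti\psi_k\,dS$, and put $\Gamma_k=0$ otherwise. Write $\widehat\Gamma(k)=\int e^{2ikr}\Gamma(r)\,dr$. By \eqref{Fprime} and Lemma \ref{lem-rough},
\[
|F'(k+i\eta)|\lesssim|\widehat{\Gamma_k}(k)|+\epsilon^2Q_J/\eta .
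\]
For $0\le j\le L$ let $k_j$ be the centre of the dyadic subinterval of $J$ of length $2^j\eta$ which contains $k$. We decompose
\[
\Gamma_k=(\Gamma_k-\Gamma_{k_0})+\sum_{j=0}^{L-1}(\Gamma_{k_j}-\Gamma_{k_{j+1}})+\Gamma_{k_L}.
\]
By \eqref{holder}, the first term has $L^1$ norm $O(\epsilon^2Q_J/\eta)$.

The $j$-th term of the sum does not depend on $k$ within a dyadic interval of length $2^j\eta$. The profiles at $k_j$ and $k_{j+1}$ differ in norm by $O(d_j)$, where $d_j=\epsilon2^{j/2}(Q_J/\eta)^{1/2}$. By \eqref{flux} and \eqref{out}, this term is therefore a sum $\Gamma'+\Gamma''$ with
\[
\|\Gamma'\|_{L^2}\lesssim\epsilon\,Q_J^{1/2}d_j,\qquad \|\Gamma''\|_{L^1}\lesssim\epsilon^2(Q_J/\eta)^{1/2}d_j\lesssim\epsilon^2Q_J/\eta .
\]
By Plancherel's theorem, the quadratic mean of $\widehat{\Gamma'}$ over that interval is
\[
\lesssim(2^j\eta)^{-1/2}\|\Gamma'\|_{L^2}\lesssim\epsilon^2Q_J/\eta .
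\]
The same argument applies to $\Gamma_{k_L}$, since $\|\psi\|\lesssim d_L$. Adding the $L+2$ contributions proves the claim.
\end{proof}

\begin{theorem}\label{thm-ac}
Under Assumption \ref{ass}, the spectrum of $H_A$ in $(0,\infty)$ is purely absolutely continuous. In particular this holds under \eqref{decay} with $a>1/4$.
\end{theorem}

\begin{proof}
Let $\chi\ge0$ be smooth, nonzero and supported in the interior of $I$. Put $m(\eta)=\int\chi(k)Q(k+i\eta)^2dk$, so that $m\gtrsim1$, and put $\tau(\eta)=\epsilon^4\log^2(1/\epsilon)$ with $\epsilon=\varepsilon(\eta^{-1/8})$. Since $\Delta Q^2=2|F'|^2$,
\[
m''=2\int\chi|F'|^2\,dk-\int\chi''Q^2\,dk\lesssim\eta^{-2}\tau(\e t a)\,m+\eta^{-1/15}.
\]
Here we used Proposition \ref{prop-mean} and $Q^2\lesssim\eta^{-1/15}$. The latter bound also absorbs the variation of $\chi$ over each $J$, which is $O(\eta^{1/2})$. Taylor's formula at a fixed small $\eta_0$ now gives
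\[
m(\eta)\le C+C\int_\eta^{\eta_0}\tau(t)\,m(t)\,\frac{dt}t .
\]
By Assumption \ref{ass} and Gronwall's lemma, $m$ is bounded. So the spectral measure of $T$ in the state $f$ has a locally square integrable density on $(0,\infty)$, for a dense set of $f$. The reflection $x\mapsto-x$ turns $-T$ into an operator of the same kind, which settles $(-\infty,0)$. Finally, $H_A=T^2$.
\end{proof}

\section{\bf Preliminary results on waveguides}\label{sec-guides}

We turn to the example, and no longer use the Poincar\'e gauge. Fix $I$ and $0<a<1/4$. For a large scale $R$ we set
\begin{equation}\label{param}
w=R^{0.34},\quad M=\log^2R,\quad \epsilon=(\log R)^{-a},\quad K=(\log R)^\delta,\quad \delta=\tfrac13(1-4a).
\end{equation}

\subsection{A norm for errors}
For a family $g:I\to L^2(\R^3,\C^2)$ let
\[
[g]=\sup_{H,\,\eta>0}\Big(\int_I\eta\,\|(H-k^2-i\eta)^{-1}g(k)\|^2\,dk\Big)^{1/2},
\]
where $H$ runs over all self-adjoint operators. Multiplication by a measurable scalar function of modulus one does not change $[g]$.

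\begin{lemma}\label{lem-norm}
{\rm(i)} Suppose that $g$ is $C^1$ on each interval $J$ of a finite partition of $I$. Then for every $L>0$,
\[
[g]^2\lesssim\sum_J\big(|J|+L^{-1}\big)\sup_J\big(L\|g\|^2+L^{-1}\|\partial_kg\|^2\big).
\]
{\rm(ii)} If $g(k,\rho)$ is smooth in $\rho=e^{i\theta}$, and $\rho(k)$ is measurable and unimodular, then
\[
[g(\cdot,\rho(\cdot))]\lesssim\sup_{\theta,\ j\le2}\,[\partial_\theta^jg(\cdot,e^{i\theta})] .
\]
\end{lemma}

\begin{proof}
For constant $g$ the spectral theorem gives $[g]\lesssim\|g\|$. On an interval of length at most $1/L$, write $g(k)=g(k_0)+\int_{k_0}^k\partial_kg$. By Minkowski's inequality, this interval contributes $O(\sup\|g\|^2+L^{-2}\sup\|\partial_kg\|^2)$ to $[g]^2$. Summation gives (i). For (ii), expand $g$ in a Fourier series in $\theta$.
\end{proof}

A quantity is \emph{tame} if it is bounded by a power of $\log R$. A function of one variable is \emph{slow} if, for each $j\ge0$, its $j$-th derivative times $R^j$ is tame. We call $g$ \emph{negligible} if
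\[
R^{0.52}\big(\|g\|+R^{-1}\|\partial_kg\|\big)\quad\text{is tame.}
\]
In that case $[g]\lesssim R^{-0.01}$. The \emph{error} of a family $\psi_k$ is $(H_A-k^2)\psi_k$, and $\psi_k$ is a \emph{wave} in a region if its error is negligible there.

We use coordinates $x=(y,s)\in\R^2\times\R$ and work in slabs of length $O(R)$. The \emph{size} of a term is its $L^2$ norm on cross-sections, up to tame factors. Errors of size $w^{-3}=R^{-1.02}$ are thus admissible. In the formulas below, $k$ enters only through phases with $k$-derivative $O(R)$ and through profiles which vary in $k$ on a scale at least $1/R$. Each size estimate therefore persists after applying $R^{-1}\partial_k$, and we do not repeat this.

\subsection{Straight guides}
For $A=-U(y,s)\,ds$ we have $|B|=|\nabla_yU|$ and
\begin{equation}\label{parax}
e^{-iks}(H_A-k^2)e^{iks}=\big(2kP_s+P_y^2+2kU\big)+(P_s+U)^2-\sigma\cdot B .
\end{equation}
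We solve the equation given by the first bracket adiabatically.

Fix an even nonzero function $0\le u\in C_0^\infty(-1,1)$, so small that $-\partial_x^2-4ku$ has only one negative eigenvalue for $k$ near $I$. Let $b_0$ be a large constant. We use the following paths of operators $h_t=-\partial_x^2+kV_t(x)$, in which the indicated parameter is an affine function of $t\in[0,1]$.

\begin{enumerate}
\item[(P1)] $V=-c_1u(c_2x)$, with $c_1,c_2\sim1$ smooth functions of $t$.
\item[(P2)] $V=-(1-t)u(x)+tx^2$.
\item[(P3)] $V=-u(x+b)-u(x-b)$. We follow the even state for $0\le b\le M$ and the odd state for $b_0\le b\le M$.
\item[(P4)] $V=-cu(x+b)-u(x-b)$. First $c$ goes from $1$ to $2$ with $b=b_0$, then $b$ goes to $M$. We follow both bound states.
\item[(P5)] $V=u(x-b)-u(x+b)$, with $b_0\le b\le M$.
\item[(P6)] $V=c\,\theta^2\big(u(\theta(x-M))-u(\theta(x+M))\big)$ on $\R/4M\Z$. First $c$ goes from $0$ to $1$ with $\theta=b_0/M$, then $\theta$ goes to $1$.
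\end{enumerate}

Unless stated otherwise we follow the ground state. Let $\lambda$ be the eigenvalue, let $\phi$ be the real normalised eigenfunction, and let $\wti\phi=(h_t-\lambda)^{-1}\partial_t\phi$, chosen orthogonal to $\phi$.

\begin{lemma}\label{lem-paths}
All derivatives of $\lambda,\phi,\wti\phi$ in $(t,k,x)$ are tame. In {\rm(P1)--(P5)}, those of $\phi$ and $\wti\phi$ decay exponentially with the distance to the wells. When $b=M$ or $\theta=1$, the eigenfunctions agree up to $O(R^{-\infty})$ with the states of the single wells or, in {\rm(P3)}, with their even and odd combinations.
\end{lemma}

\begin{proof}
We first check that $\lambda$ has distance $\gtrsim M^{-2}$ from the rest of the spectrum, within its parity sector in the case (P3). Eigenvalues on the line, and ground states on the circle, are simple. So compactness settles all fixed compact ranges of parameters, apart from $t\to0$ in (P2). There $\lambda\le-c$, while the rest of the spectrum is nonnegative. The same is true in (P5).

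In (P3) and (P4), splitting the kinetic energy in halves shows that there are at most two negative eigenvalues. Trial functions at the wells show that those which we follow are $\le-c$. In (P3) they have opposite parity. In (P4) they have distinct limits as $b\to\infty$.

In (P6), rescaling by $\theta$ gives a circle of length $4b$, where $b=\theta M$. For large $b$ the lowest eigenvalue is $\le-c$, and the next is $\ge-Cb^{-2}$ by the IMS localisation formula. Scaling back, the gap is $\gtrsim\theta^2$.

Now differentiate $(h_t-\lambda)\phi=0$ and $\|\phi\|=1$ repeatedly. At each step the gap gives a tame $L^2$ bound. On the line, $kV-\lambda\ge c$ outside a fixed neighbourhood of the wells, so comparison with exponentials gives the decay. The equation controls the $x$-derivatives. The same argument applies to $\wti\phi$. Finally, the functions named in the last assertion solve the eigenvalue equation up to $O(e^{-cM})$. The gap gives that assertion, and interpolation extends it to derivatives.
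\end{proof}

\begin{lemma}\label{lem-adiab}
Let $V^1_t,V^2_t$ be paths among {\rm(P1)--(P5)}. Let $t(s)$ be slow, let $q(s)\in\R^2$ be such that $R^{-0.4}q$ is slow, and put
\[
U=\frac1{2w^2}\sum_{j=1}^2V^j_{t(s)}\Big(\frac{y_j-q_j}{w}\Big).
\]
With $\Theta_j'=\lambda^j/(2kw^2)$, the function
\begin{equation}\label{wave}
e^{iks+ikq'\cdot(y-q)}\prod_{j=1}^2w^{-1/2}e^{-i\Theta_j}\big(\phi^j+2ikw^2t'\,\wti\phi^j\big)\Big(\frac{y_j-q_j}w\Big),
\end{equation}
multiplied by any constant unit spinor, is a wave.
\end{lemma}

\begin{proof}
Let $q=0$, and apply the first bracket of \eqref{parax} to the product. The terms containing $\lambda^j$ and $t'\partial_t\phi^j$ cancel. What remains comes from $4k^2w^2\partial_s(t'\wti\phi^j)$ and has size $w^2R^{-2}$. The shift by $q$ adds the factor
\begin{equation}\label{galilei}
2k^2q''\cdot(y-q)-k^2|q'|^2,
\end{equation}
which produces a term of size $R^{-1.2}$. The last two terms in \eqref{parax} have sizes $w^{-4}$ and $w^{-3}$.
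\end{proof}

\subsection{Cutting and gluing}\label{ssec-glue}
By Lemma \ref{lem-paths} we may cut off $U$ and the wave at a distance of order $wM$ from the wells, and we may vary the cutoff slowly. Then $R^{1.02}|B|$ is tame. For (P2) we cut off at $|y|\sim\epsilon R^{0.36}$ instead, which gives $|B|\lesssim\epsilon/R$.

Suppose that two waves agree up to size $R^{-0.02}$, together with their gradients, on a stretch whose length is $R$ up to a tame factor. Suppose also that their vector potentials agree up to $O(R^{-1.02})$ in $C^1$ on the supports of the waves. Then a slow partition of unity in $s$ glues them to a wave.

A \emph{guide} is a translate of the cut-off potential with $V^1=V^2=-u$. The coefficient of its wave \eqref{wave} is called the \emph{amplitude}. A \emph{device} is a vector potential glued from the pieces of this section which begins and ends with guides. A \emph{phase} is a factor $e^{i\Omega(k)}$ with $\Omega$ real and $\Omega'=O(R)$. Translates of a device within the same slab produce the same phases. We shall use three further facts.

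\begin{itemize}
\item Adding $\alpha'(s)$ to $U$ inside a guide, with $\alpha$ slow, multiplies the wave by $e^{-i\alpha(s)}$. Thus an amplitude can be multiplied by any unimodular constant.
\item The map $\psi\mapsto\sigma_2\bar\psi$ intertwines $H_A$ and $H_{-A}$. Changing the sign of a guide therefore gives a \emph{backward guide}, whose waves contain $e^{-iks}$. Changing the sign of a device conjugates its amplitudes.
\item The first bracket in \eqref{parax} is preserved by $s\mapsto-s$ combined with complex conjugation. If a device takes amplitudes $X$ to $Y$, then its mirror image, with $U$ reflected, takes $\bar Y$ to $\bar X$.
\end{itemize}

\subsection{Bends}
Let $\gamma(s)$ be a plane curve parametrised by arc length, with slow tangent angle $\vartheta$ and curvature $\vartheta'=o(\epsilon/R)$. Let $\gamma''=\vartheta'\nu$, and let $e=\gamma'\wedge\nu$ be the unit normal of its plane. In the coordinates $x=\gamma(s)+y_1\nu+y_2e$ take $A=-U\,ds$ with $U=|y|^2/(2w^4)$, cut off as for (P2). Let $\Phi$ be the normalised Gaussian ground state of $P_y^2+kw^{-4}|y|^2$, and put
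\begin{equation}\label{beta}
\beta(k)=k-k^{-1/2}w^{-2},\qquad q=-kw^4\vartheta' .
\end{equation}

\begin{lemma}\label{lem-bend}
Here $|B|\lesssim\epsilon/R$, and for every constant unit spinor $\xi$ the function
\[
\exp\Big(i\beta s+\tfrac i2k^2w^4\!\int^s\!\vartheta'^2+ikq'(y_1-q)\Big)\,\Phi(y_1-q,y_2)\,e^{-i\vartheta\,\sigma\cdot e/2}\,\xi
\]
is a wave.
\end{lemma}

\begin{proof}
Since $q=o(\epsilon R^{0.36})$, the Gaussian stays away from the cutoff. The metric is $dy^2+(1-\vartheta'y_1)^2ds^2$, and $|\vartheta'y_1|\lesssim R^{-0.64}$. After $e^{iks}$ is removed, each factor $P_s+U$ also costs $R^{-0.64}$. Up to terms of size $R^{-1.28}$, the conjugated operator is therefore
\[
2kP_s+P_y^2+kw^{-4}|y|^2+2k^2\vartheta'y_1-\sigma\cdot B .
\]
Its scalar potential equals $kw^{-4}((y_1-q)^2+y_2^2)-k^3w^4\vartheta'^2$. Moreover,
\[
B=w^{-4}(y_1e-y_2\nu)/(1-\vartheta'y_1)
\]
acts on the Gaussian as $-k\vartheta'e$, up to size $w^{-3}$. The derivative of the spin factor cancels this term. Only \eqref{galilei} remains.
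\end{proof}

We only use curves whose initial and final tangents agree, joined to guides by (P2). Such a curve leaves the spinor unchanged. It multiplies the amplitude by a phase which depends only on its length and on $\int\vartheta'^2$. The three facts above remain valid for devices containing these curves.

\begin{lemma}\label{lem-mz}
Let $L\le R$ with $R/L$ tame, let $0\le\ell=o(\epsilon^2L^3R^{-2})$, and let $0\le\alpha\le2\pi$. There is a device of length $L$ with $|B|\lesssim\epsilon/R$ which splits one guide into two, at distance $\sim R^{0.37}$, with amplitudes
\[
e^{i\Omega(k)}\Big(\cos\frac{\ell\beta(k)-\alpha}2,\ \sin\frac{\ell\beta(k)-\alpha}2\Big).
\]
The phase does not depend on $\alpha$. The device lies in $|y_1|\lesssim\sqrt{\ell L}+R^{0.37}$, $|y_2|\lesssim R^{0.36}$.
\end{lemma}

\begin{proof}
Apply (P1) and (P3) in the variable $y_1$. This splits the guide into two arms with equal amplitudes. Shift the arms apart by $R^{0.37}$.

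Let each arm make an outward excursion consisting of four bends of length $\sim L$, by the angles $\vartheta_0,-\vartheta_0,-\vartheta_0,\vartheta_0$. In one arm insert two slanted straight segments of total length $L'\sim L$. In the other insert an unslanted segment of length $L'\cos\vartheta_0$. Choose $L'(1-\cos\vartheta_0)=\ell$. The curvature is $O(\sqrt{\ell/L^3})=o(\epsilon/R)$. By Lemma \ref{lem-bend}, the two amplitudes now differ by the factor $e^{i\ell\beta}$. Multiply them by $e^{\mp i\alpha/2}$ and shift the arms back together.

Next run (P3) from $b=M$ to $b=b_0$, then run (P4), and restore the depth of the left well by (P1). The even combination of the arms ends in the left guide and the odd combination in the right one. This gives the asserted amplitudes, except for separate phases $e^{i\Omega_0}$ and $e^{i\Omega_1}$ on the two exits.

To equalise these, shift the exits apart and pass each through one more such device without excursions. Take $\alpha=\pi$ for the left exit and $\alpha=0$ for the right one, and switch off the two empty guides. Both amplitudes have then acquired $e^{i(\Omega_0+\Omega_1)}$.
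\end{proof}

\section{\bf A weak mirror}\label{sec-mirror}

\subsection{Sorting by energy}
Fix $\ell_0>0$ with $\ell_0\max I<1$, and choose $N=2^n\ell_0\sim\epsilon^2R/K$.

\begin{lemma}\label{lem-sort}
There is a device of length $R$, contained in $|y|=o(R)$ and with $|B|\lesssim\epsilon/R$, which splits one guide into guides at mutual distance at least $R^{0.42}$. We call them leaves. Their amplitudes are $e^{i\Omega(k)}a_m(k)$ with $a_m$ real, and there are labels $k_m\in I$ such that for all $k\in I$,
\begin{equation}\label{sort}
\sum_ma_m^2=1,\qquad\sum_m|a_m'|^2\lesssim R^2,\qquad\sum_{|k_m-k|>K/N}a_m(k)^2\lesssim\log^{-20}R .
\end{equation}
The device is disjoint from its translate by $(R^{0.39},R^{0.39},0)$.
\end{lemma}

\begin{proof}
We form a binary tree of the devices from Lemma \ref{lem-mz}, and regard squared amplitudes as probabilities.

\emph{Tuning.} A \emph{run} of length $j$ consists of $j$ levels with outcomes $x_1,\dots,x_j\in\{0,1\}$. Its $i$-th level uses
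\[
\ell=N2^{-i},\qquad \alpha=2\pi2^{-i}\sum_{l<i}2^{l-1}x_l .
\]
Put $x=\sum_l2^{l-1}x_l$ and $\gamma=N\beta(k)-2\pi x$. The outcome $x$ has probability
\[
\prod_{i=1}^j\cos^2(2^{-i-1}\gamma)=\frac{\sin^2(\gamma/2)}{4^j\sin^2(2^{-j-1}\gamma)}\lesssim\dist(\gamma,2^{j+1}\pi\Z)^{-2}.
\]
Thus the run determines $N\beta$ modulo $2^{j+1}\pi$, with error at most $t$ except with probability $O(1/t)$.

Fix an integer $p\ge20/\delta$. Use one run of length $n$, and $2p+1$ runs of length $n'$, where $2^{n'}\sim\log^{21}R$. Interleave their levels in order of decreasing $\ell$. The runs are independent. Except with probability $O(\log^{-20}R)$, the long run determines $N\beta$ up to $\log^{20}R$, which removes the ambiguity from the short runs. The median of the short runs is then within $K/2$ of $N\beta$, except with probability $O(K^{-p-1})$. Let $k_m$ be the point of $I$ at which $N\beta$ is closest to this median. Since $\beta'=1+o(1)$, the last bound in \eqref{sort} follows. The other two hold because the $i$-th level of the tree acts as an isometry with $k$-derivative $O(\ell_i)$, where $\ell_i\lesssim N2^{-i/(2p+2)}$ is its path difference.

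\emph{Layout.} Give the $i$-th level the length $L_i\sim R/i^2$. Then $\ell_i/L_i^3\lesssim N/R^3$, so Lemma \ref{lem-mz} applies. Let $i_2=n+(2p+1)n'$ be the number of levels, and let $i_1=i_2-\lfloor0.45n\rfloor$. After level $i$, move the two exits by opposite bends through
\[
\pm R^{0.98}2^{-i}\ \text{ in }y_2\quad(i\le i_1),\qquad\pm R^{0.98}2^{i_1-i}\ \text{ in }y_1\quad(i>i_1).
\]
This needs curvature at most $R^{-1.02+o(1)}$ and gives a common phase.

For $i\le i_1$, different nodes are separated in $y_2$ by at least $R^{0.43-o(1)}$. For $i>i_1$, nodes with equal $y_2$ are separated in $y_1$ by $\gtrsim R^{0.53}2^{i_2-i}$, while their excursions are only $O((2^{i_2-i}R)^{1/2})$. So the nodes are disjoint. Moreover, any two guides at the same $s$ either differ by at least $R^{0.42}$ in $y_2$, or differ by $O(R^{0.37})$ in one of the two coordinates. This proves the assertion about the translate.

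On each level the errors have disjoint supports and square summable coefficients, and there are $O(\log R)$ levels. Hence the total error is negligible.
\end{proof}

\subsection{The grating}
A \emph{pair} at scale $R$ consists of a guide at $y=-(wM,wM)$ and a backward guide at $y=(wM,wM)$. Fix a unit vector $e$ orthogonal to the axis, and a unit spinor $\xi$. We say that the pair \emph{carries} $X=(X^+,X^-)\in\C^2$ if its two waves have the coefficients $X^+\xi$ and $X^-(\sigma\cdot e)\xi$.

Use (P5) in both variables to bring the two guides to $b=b_0$, keep them there over a length $R$, and separate them again. On the middle stretch, $P_y^2\pm2kU$ have positive normalised ground states $\Phi_\pm$, with the same eigenvalue $\lambda_*w^{-2}$. Their overlap $m(k)=\la\Phi_+,\Phi_-\ra>0$ does not depend on $R$. Put $\beta_*(k)=k-\lambda_*/(2kw^2)$, and measure $s$ from the start of the stretch.

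Fix a nonzero $0\le\chi_0\in C_0^\infty(0,1)$. Given $\kappa$ near $I$ and $\theta\in\R$, we add the vector potential
\begin{equation}\label{grating}
\frac{\epsilon}{R\beta_*(\kappa)}\,\chi_0(s/R)\,\sin\big(2\beta_*(\kappa)s+\theta\big)\ e_3\wedge e ,
\end{equation}
cut off at $|y|\sim wM$. Here $e_3$ is the direction of the axis. The added field is $O(\epsilon/R)$. Let $\mu=2R(\beta_*(k)-\beta_*(\kappa))$, and let $S_\kappa(k)\in SU(1,1)$ be the transfer matrix over $0\le t\le1$ of
\begin{equation}\label{ode}
Y'=\begin{pmatrix}0&c\\ \bar c&0\end{pmatrix}Y,\qquad c(t)=\frac{\epsilon\,m(k)}{2ik}\,\chi_0(t)\,e^{i\theta-i\mu t}.
\end{equation}

\begin{lemma}\label{lem-grating}
If $\mu$ is tame, then for bounded $X$ there is a wave through the grating which takes $X$ to $S_\kappa(k)X$. The off-diagonal entries of $S_\kappa$ have modulus $\sim\epsilon$ for $|\mu|\le1$. For $|\mu|\ge1$,
\begin{equation}\label{off}
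|S_\kappa-1|+R^{-1}|\partial_kS_\kappa|\lesssim\epsilon^2|\mu|^{-1}+\epsilon|\mu|^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Up to size $(Rw)^{-1}$, the potential \eqref{grating} acts only through the spin term
\[
2\epsilon R^{-1}\chi_0\cos(2\beta_*(\kappa)s+\theta)\,\sigma\cdot e .
\]
Write $\beta_*=\beta_*(k)$ and start from
\[
Y^+(s/R)\,e^{i\beta_*s}\Phi_+\xi+Y^-(s/R)\,e^{-i\beta_*s}\Phi_-(\sigma\cdot e)\xi .
\]
By \eqref{ode}, the multiples of $e^{\pm i\beta_*s}\Phi_\pm$ cancel in the error. The remaining terms of size $1/R$ are
\[
R^{-1}e^{\pm3i\beta_*s}\Phi_\pm\qquad\text{and}\qquad R^{-1}e^{\mp i\beta_*s}(\Phi_\pm-m\Phi_\mp),
\]
with slow spinor coefficients supported in the grating.

We correct the ansatz by subtracting the first terms divided by $8k^2$, and the second terms with $(P_y^2\mp2kU-\lambda_*w^{-2})^{-1}$ applied to them. The latter is possible because $\Phi_\pm-m\Phi_\mp\perp\Phi_\mp$. The corrections have sizes $R^{-1}$ and $w^2R^{-1}$. They decay exponentially in $|y|/w$, since the eigenvalue lies below the rest of the spectrum. By \eqref{parax} they leave errors of size $R^{-1}w^{-2}$ and $w^2R^{-2}$, which are negligible.

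Let $C(t)$ be the matrix in \eqref{ode}, and let $\mathcal Y$ be the fundamental solution. Integration by parts gives
\[
S_\kappa-1=\int_0^1C+\int_0^1\Big(\int_t^1C\Big)C(t)\mathcal Y(t)\,dt .
\]
For $|\mu|\le1$ the first term has modulus $\sim\epsilon$ and the second is $O(\epsilon^2)$. For $|\mu|\ge1$ we have $\int_0^1C=O(\epsilon\mu^{-2})$ and $\int_t^1C=O(\epsilon|\mu|^{-1})$. These bounds also hold for $R^{-1}\partial_kC$, and \eqref{off} follows.
\end{proof}

\subsection{One stage}

\begin{proposition}\label{prop-stage}
For $\theta\in\R/2\pi\Z$ and $t\in\R/\Z$ there is a device in $R\le s\le20R$, $|y|=o(R)$, with $|B|\lesssim\epsilon/R$, which joins a pair at scale $R$ to a pair at scale $20R$. There are matrices
\[
S(k)=\begin{pmatrix}\mathsf p&\mathsf q\\ \bar{\mathsf q}&\bar{\mathsf p}\end{pmatrix}\in SU(1,1),
\]
independent of $e$ and $\xi$, with the following properties.

{\rm(a)} There is a function, linear in $X$ and in $\xi$, which carries $X$ at the entrance and $S(k)X$ at the exit. For constant $X$ its error $g$ satisfies
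\[
[g]\lesssim(\log R)^{-1-\delta/2}|X||\xi| .
\]
The same holds for a sum over disjoint rotated copies with spinors $\xi_n(k)$, if $|\xi|$ is replaced by the norm of $(\xi_n)$ in $C^1(I;\ell^2)$.

{\rm(b)} The numbers $\mathsf p$ and $e^{-i\theta}\mathsf q$ do not depend on $\theta$. For each $k\in I$ we have $|\mathsf q|\lesssim\epsilon$ and $\int_0^1|\mathsf q|^2dt\sim1/\log R$.
\end{proposition}

\begin{proof}
Shift the two guides until they differ by $(R^{0.39},R^{0.39})$. Attach the tree of Lemma \ref{lem-sort} to the forward guide, and its translate with the opposite sign to the backward guide. Each leaf now has a backward partner, with the same real factor $a_m(k)$.

Continue all leaves straight for a length $R$. Shift each leaf and its partner together to form a pair, insert a grating, shift them apart, and continue straight for another length $R$. Then attach the mirror images of the two trees. Since the $a_m$ are real, these merge amplitudes proportional to $(a_m)$ into a single guide. Pass to the scale $20R$ by (P1) and a shift.

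Put $\Delta=K^2/N$, and let $\kappa(k)$ be the point of $\Delta(t+\Z)$ nearest to $k$. The grating in leaf $m$ has the parameters $\kappa(k_m)$ and $\theta$. We define $S(k)$ to be $S_{\kappa(k)}(k)$, multiplied on both sides by the matrices $\operatorname{diag}(e^{i\Omega},e^{-i\Omega})$ of the common phases. By \eqref{param},
\begin{equation}\label{rate}
R\Delta\sim K^3\epsilon^{-2},\qquad\frac{\epsilon^2}{R\Delta}\sim\frac{\epsilon^4}{K^3}=\frac1{\log R}.
\end{equation}
As $t$ varies, $k-\kappa(k)$ is uniformly distributed in $[-\Delta/2,\Delta/2]$. So (b) follows from Lemma \ref{lem-grating}.

To prove (a), give leaf $m$ the amplitudes $a_mX$ before the gratings and $a_mS_{\kappa(k)}X$ after them. Here we suppress the common phases. These amplitudes extend to waves in the trees, and it remains to join the two sides.

Divide each interval on which $\kappa(k)$ is constant into $\lceil K\rceil$ equal parts $J$. For $k\in J$, call leaf $m$ \emph{good} if $\dist(k_m,J)\le K/N$. In the other leaves we cut off both waves on the straight stretches. By \eqref{sort}, the resulting error satisfies $\|g\|^2\lesssim R^{-1}\log^{-20}R$ and $\|\partial_kg\|^2\lesssim R$. Lemma \ref{lem-norm} with $L=R\log^{10}R$ gives $[g]\lesssim\log^{-5}R$.

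In a good leaf we use the wave from Lemma \ref{lem-grating}. It has the required exit amplitudes if $\kappa(k_m)=\kappa(k)$. This equality can fail only for $O(1)$ intervals $J$ next to each jump of $\kappa$, and for these $\sum(|J|+R^{-1})\lesssim1/K$. On such an interval, both $\kappa(k)$ and $\kappa(k_m)$ have distance at least $\Delta/4$ from $k$. By \eqref{off} and \eqref{rate}, the two transfer matrices then differ by $O(1/\log R)$, also after applying $R^{-1}\partial_k$. We remove this difference by a cutoff on the second straight stretch. Lemma \ref{lem-norm} with $L=R$ bounds the resulting error by $O(K^{-1/2}/\log R)$.

This proves (a) for one copy. For disjoint copies, the squares of the $L^2$ norms used above add.
\end{proof}

We also use \emph{idle stages}, which only change the scale by (P1) and a shift. They lie in $|y|\le7wM$, have $\mathsf q=0$, and have negligible errors.

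\section{\bf Absence of absolutely continuous spectrum}\label{sec-sc}

Let $\mu_f'$ be the density of the absolutely continuous part of the spectral measure of $H_A$ in the state $f$.

\begin{proposition}\label{prop-block}
Let $A_0\in C_0^\infty(\R^3,\R^3)$, $f\in C_0^\infty(\R^3,\C^2)$ and $\gamma,r_0>0$. There are $r_1>r_0$ and $A_1\in C_0^\infty(\{r_0<|x|<r_1\})$ such that
\[
|\curl A_1|\le C_{I,a}\,|x|^{-1}(\log|x|)^{-a},
\]
and such that every smooth $A$ which equals $A_0+A_1$ for $|x|<r_1$ satisfies
\begin{equation}\label{small}
\int_I\min\big\{1,\mu_f'(k^2)^{1/2}\big\}\,dk\le\gamma .
\end{equation}
\end{proposition}

\begin{proof}
For most $k$ we construct a compactly supported approximate solution of $(H_A-k^2)\psi=f$.

\emph{Step 1: the interior.} For $\omega\in S^2$ let $e(\omega)$ be the unit tangent vector pointing north. It is even in $\omega$, and smooth away from the poles. The operator $(\mathcal Jg)(\omega)=\sigma\cdot e(\omega)\,g(-\omega)$ satisfies $\mathcal J^2=1$.

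Let $\mathcal U$ be a ball containing the supports of $A_0$ and $f$. For $h\in L^2(\mathcal U)$, an even function $0\le\chi\le1$ on $S^2$, and $\rho\in\C\setminus\{\pm1\}$, define
\begin{gather*}
F_h(\omega)=\frac1{4\pi}\int e^{-ik\omega\cdot x}h(x)\,dx,\qquad g_h=-\rho(\rho+\mathcal J)^{-1}\chi F_h,\\
G_\chi h(x)=\int\frac{e^{ik|x-x'|}}{4\pi|x-x'|}\,h(x')\,dx'+\frac{ik}{2\pi}\int_{S^2}e^{ik\omega\cdot x}g_h(\omega)\,d\omega .
\end{gather*}
Then $(-\Delta-k^2)G_\chi h=h$. The operator $Z=H_{A_0}+\Delta$ has first order and coefficients supported in $\mathcal U$, so $ZG_\chi$ is compact on $L^2(\mathcal U)$.

For $\rho=0$ the operator $ZG_\chi$ is entire in $k$, and its norm tends to zero as $k\to i\infty$. Apply the analytic Fredholm theorem first in $k$ and then in $\rho$. It shows that $1+ZG_1$ is invertible on a relatively open subset of $I\times\{|\rho|=1\}$ of full measure. Choose a smooth function $0\le\zeta(k,\rho)\le1$, compactly supported in that subset, such that $\iint(1-\zeta)$ is small.

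Next choose $\chi$ smooth, zero near the poles, and close to $1$ in $L^2$. On $\supp\zeta$, the operator $ZG_\chi$ is close to $ZG_1$, together with its derivatives in $(k,\rho)$. Hence $h=\zeta(1+ZG_\chi)^{-1}f$ is smooth in $(k,\rho)$, with bounds independent of $\chi$. The function $v=G_\chi h$ solves $(H_{A_0}-k^2)v=\zeta f$. With $\Xi=\chi F_h+g_h$ we have $-g_h(-\omega)=\rho\,\sigma\cdot e(\omega)\,\Xi(\omega)$. So stationary phase gives
\begin{equation}\label{far}
v=\frac{e^{ikr}}r\,\Xi+\frac{e^{-ikr}}r\,\rho\,(\sigma\cdot e)\,\Xi+\frac{e^{ikr}}r(1-\chi)F_h+O(r^{-2}).
\end{equation}
The remainder keeps its order under $\nabla_x$, $\partial_\rho$ and $r^{-1}\partial_k$.

\emph{Step 2: lenses.} Let $R=20^{j_0}$ be large. Divide $S^2$ into patches of diameter $\sim R^{-1/5}$, for instance by projecting a grid on a cube. Choose cutoffs $\chi_\alpha$ inside the patches, smooth at scale $R^{-1/4}$ and with supports separated by that distance. We can arrange that $\sum\chi_\alpha=1$ outside a set of measure $O(R^{-1/20})$.

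In $R\le r\le2R$, pass by a radial cutoff from $v$ to the first two terms of \eqref{far} multiplied by $\sum\chi_\alpha$. By Lemma \ref{lem-norm}, dropping the third term causes an error with $[g]\le C\|1-\chi\|_{L^2}$, where $C$ is independent of $\chi$ and $R$. The other errors are negligible.

On each patch take normal coordinates $y/R$. For $r\ge2R$ let $A=-U\,dr$, where
\[
U=\frac{R^2}{2r^2w^2}\big(V_{t(r)}(y_1/w)+V_{t(r)}(y_2/w)\big),
\]
and $V_t$ runs through the periodic path (P6) in $2R\le r\le3R$. We cut off $U$ outside $\supp\chi_\alpha$. Conjugating $H_A-k^2$ by $e^{\pm ikr}/r$ gives
\[
\pm2k(P_r+U)-r^{-2}\Delta_{S^2}+(P_r+U)^2-\sigma\cdot B .
\]
Let $b_+$ be $4wM$ times the product in \eqref{wave}, with $q=0$ and with $w^2$ replaced by $w^2r^2/R^2$ in $\Theta_j'$ and in the coefficient of $\wti\phi^j$. Then $b_+=1$ at $r=2R$. As $U$ is odd in $y$, the function $b_-(y)=\overline{b_+(-y)}$ serves for the lower sign. Multiply the outgoing term by $b_+$ and the incoming term by $b_-$.

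Compared with Lemma \ref{lem-adiab} there are two new errors. Replacing $\Delta_{S^2}$ by $R^2\Delta_y$ costs $R^{-2/5}w^{-2}=R^{-1.08}$. Derivatives falling on $\chi_\alpha\Xi$ or $\chi_\alpha(\sigma\cdot e)\Xi$ cost $R^{-3/4}w^{-1}=R^{-1.09}$. Both are negligible.

For $3R\le r\le4R$ the function $b_+$ is concentrated at one well in each period cell, and $b_-$ at one well of $-U$. Let $\omega_n$ be the centres of the cells. Along the ray through $\omega_n$ use Cartesian coordinates whose transverse axes agree with the coordinate axes up to $O(R^{-2/5})$. On the wells $r-s=O(w^2M^2/R)$, and $\chi_\alpha$ varies by $O(wMR^{-3/4})$. Our function therefore agrees up to size $R^{-0.3}$ with the waves of Lemma \ref{lem-adiab} for wells of width $ws/R$ centred at $\mp(wM,wM)s/R$. The vector potentials agree up to $O(R^{-1.07})$. We glue as in Subsection \ref{ssec-glue} and discard the empty cells. By (P1) and shifts, we arrive at $s=20R$ with one pair at scale $20R$ on each remaining ray.

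Up to a common matrix $\operatorname{diag}(e^{i\Omega},e^{-i\Omega})$, the $n$-th pair carries $X=(1,\rho)$, with
\[
e=e(\omega_n),\qquad\xi_n=\frac{4wM}R\,(\chi_\alpha\Xi)(\omega_n).
\]
The sequence $(\xi_n)$ and its derivatives in $(k,\rho)$ are bounded in $\ell^2$, uniformly in $R$.

\emph{Step 3: the mirror.} Continue each pair through stages at the scales $20^j$, $j_0<j<j_2$, and then cut it off over a length $20^{j_2}$. For $j<j_1$ we use idle stages. These are disjoint for different rays, since $wM/R$ decreases with the scale. For $j_1\le j<j_2$ we use Proposition \ref{prop-stage}, with the same parameters $(\theta_j,t_j)$ on all rays. These stages have width $o(20^j)$, so they are disjoint once $j_1$ is large enough. Given a large number $\Sigma$, we choose $j_2$ so that
\[
\Sigma\le\sum_{j_1\le j<j_2}\frac1j\le\Sigma+1 .
\]
This defines $A_1$, and its field satisfies the stated bound.

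Take the $(\theta_j,t_j)$ independent and uniformly distributed, and fix $k$. Let $\Pi_j$ be the product of all transfer matrices before the scale $20^j$. Averaging over $\theta_j$ multiplies its squared Hilbert--Schmidt norm by $1+2|\mathsf q_j|^2$. So Proposition \ref{prop-stage}(b) gives
\begin{equation}\label{upper}
\E\,|\Pi_j|^2\lesssim e^{C\Sigma}\qquad(j\le j_2).
\end{equation}
The two components of $\Pi_j(1,1)$ have equal modulus. At stage $j$ this modulus is multiplied by $|\mathsf p_j+\mathsf q_je^{i\theta'}|$, where $\theta'$ depends only on earlier stages. The mean of the reciprocal of this factor over $\theta_j$ is $1-\frac14|\mathsf q_j|^2+O(|\mathsf q_j|^4)$. If $\mathsf p,\mathsf q$ are the entries of $\Pi_{j_2}$, it follows that
\[
\E\,(|\mathsf p|+|\mathsf q|)^{-1}\le e^{-c\Sigma}.
\]

Define $\rho(k)$ to be the unimodular number with $|\mathsf p+\mathsf q\rho|=|\mathsf p|-|\mathsf q|$; if $\mathsf q=0$, put $\rho=e^{-i\theta_{j_1}}$. Adding the same angle to all $\theta_j$ rotates $\rho(k)$ by the opposite angle, so $\rho(k)$ is uniformly distributed. Put $X_j(k)=\Pi_j(1,\rho(k))$. Both components of $X_{j_2}$ have modulus $(|\mathsf p|+|\mathsf q|)^{-1}\le1$. Hence
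\begin{equation}\label{lower}
\E\,|X_{j_2}(k)|^2\le2e^{-c\Sigma}.
\end{equation}

\emph{Step 4: conclusion.} Take $\rho=\rho(k)$ in Steps 1 and 2, and continue the function through all stages. We obtain compactly supported functions $\psi_k\in H^2$, bounded in $k$, such that
\[
(H_A-k^2)\psi_k=\zeta(k,\rho(k))f+g_{j_0}(k)+\sum_{j_0<j\le j_2}\sum_\pm X_j^\pm(k)\,g_j^\pm(k).
\]
Here $g_{j_0}$ is the error of Step 2, and $g_{j_2}^\pm$ comes from the final cutoff. By Lemma \ref{lem-norm}(ii) and Proposition \ref{prop-stage}(a),
\[
[g_{j_0}]\le C\|1-\chi\|_{L^2}+C_\chi20^{-0.01j_0},\qquad[g_j^\pm]\le C_\chi j^{-1-\delta/2}\quad(j<j_2),\qquad[g^\pm_{j_2}]\le C_\chi .
\]
The constants may depend on $A_0$, $f$ and $\zeta$, but not on $\Sigma,j_0,j_1,j_2$ or the random parameters.

Apply $\eta^{1/2}(H_A-k^2-i\eta)^{-1}$, take norms and integrate over $I$. The left side contributes $O(\eta^{1/2})$. As $\eta\to0$, we have $\eta\|(H_A-k^2-i\eta)^{-1}f\|^2\to\pi\mu_f'(k^2)$ for almost every $k$. By Fatou's lemma and the Cauchy--Schwarz inequality, the left side of \eqref{small} is at most
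\[
\int_I\big(1-\zeta(k,\rho(k))\big)\,dk+|I|^{1/2}[g_{j_0}]+\sum_{j,\pm}\|X_j^\pm\|_{L^2(I)}\,[g_j^\pm].
\]
Insert the bounds on the errors. The resulting quantity depends only on the parameters $(\theta_j,t_j)$. By \eqref{upper} and \eqref{lower}, its expectation is at most
\[
\iint(1-\zeta)+C\|1-\chi\|_{L^2}+C_\chi e^{-c\Sigma/2}+C_\chi e^{C\Sigma}j_0^{-\delta/2}.
\]
Choose $\zeta$, $\chi$, $\Sigma$ and $j_0$, in this order, so that each term is smaller than $\gamma/4$. Then some value of the parameters gives \eqref{small}. Take $r_1$ beyond the supports of $A_1$ and of all $\psi_k$.
\end{proof}

\begin{theorem}\label{thm-sc}
Let $0\le a<1/4$ and $C>0$. There is a smooth vector potential whose field satisfies \eqref{decay} and for which $H_A$ has spectrum $[0,\infty)$, purely singular continuous in $(0,\infty)$.
\end{theorem}

\begin{proof}
Fix $a'\in(a,1/4)$. Let $(f_n)$ be a sequence in $C_0^\infty$ which is dense in $L^2$ and contains each of its members infinitely often. Apply Proposition \ref{prop-block} repeatedly, with the exponent $a'$. At step $n$ take $I=[1/(n+1),n+1]$, $f=f_n$ and $\gamma=1/n$, and let $A_0$ be the sum of the earlier potentials. Take $r_0$ larger than the previous $r_1$, and so large that the new field satisfies \eqref{decay} with the constant $C/n$. This is possible because $a'>a$.

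The sum $A$ of all these potentials is smooth, and its field satisfies \eqref{decay}. By \eqref{small}, $\mu_{f_n}'=0$ almost everywhere for every $n$. So $H_A$ has no absolutely continuous spectrum. Its spectrum is $[0,\infty)$, and by Theorem \ref{thm-hk} it has no positive eigenvalues.
\end{proof}

\begin{remark}
This behaviour is generic. Let $0\le a<1/4$, and let $\mathcal B_a$ be the closure of $\curl C_0^\infty$ in the norm given by the best constant in \eqref{decay}. The induction can be started from any $A_0\in C_0^\infty$, so the fields without absolutely continuous spectrum are dense in $\mathcal B_a$. Convergence in $\mathcal B_a$ implies uniform convergence of the Poincar\'e potentials, and hence resolvent convergence. In a complete metric space of operators with this property, those without absolutely continuous spectrum form a $G_\delta$ \cite{si}. Thus the conclusion of Theorem \ref{thm-sc} holds on a dense $G_\delta$ in $\mathcal B_a$.
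\end{remark}

\section{\bf The Dirac operator}\label{sec-dirac}

For $m\ge0$ consider, in $L^2(\R^3,\C^4)$, the operator
\[
\mathbb D=\begin{pmatrix}m&\sigma\cdot(P-A)\\ \sigma\cdot(P-A)&-m\end{pmatrix}.
\]

\begin{theorem}
Under Assumption \ref{ass}, and in particular under \eqref{decay} with $a>1/4$, the spectrum of $\mathbb D$ in $\R\setminus[-m,m]$ is purely absolutely continuous. For the fields of Theorem \ref{thm-sc}, the spectrum fills $\R\setminus(-m,m)$ and is purely singular continuous in $\R\setminus[-m,m]$.
\end{theorem}

\begin{proof}
In a spectral representation of $T$, the operator $\mathbb D$ acts as a $2\times2$ matrix with eigenvalues $\pm\sqrt{k^2+m^2}$. Hence it is unitarily equivalent to
\[
\sqrt{H_A+m^2}\oplus\big(-\sqrt{H_A+m^2}\,\big).
\]
Both assertions follow from Theorems \ref{thm-ac} and \ref{thm-sc}.
\end{proof}

\end{document}
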